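\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\sX}{\mathscr X}
\newcommand{\bS}{\mathbf S}
\newcommand{\Fb}{\overline F}
\newcommand{\kb}{\overline k}
\newcommand{\ee}{\mathrm e}
\newcommand{\et}{\mathrm{\acute et}}
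\newcommand{\rig}{\mathrm{rig}}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}

\title[Reduction of ordinary Calabi--Yau varieties]{Minimal models and good reduction of ordinary Calabi--Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of Kulikov's theorem for ordinary Calabi--Yau varieties over $k(\!(\pi)\!)$, in every dimension $n$ and every characteristic $p>0$. Such a variety acquires a projective model with trivial canonical sheaf and Frobenius split special fibre after a finite extension if and only if its $n$th $p$-adic \'etale cohomology group is potentially unramified. When $k$ is finite we deduce a criterion of N\'eron--Ogg--Shafarevich type: the special fibre can be taken to have canonical singularities exactly when this group has weight $n$. We do not assume semistable reduction, resolution of singularities or any part of the minimal model program.
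\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a perfect field of characteristic $p>0$, and put $R=k[\![\pi]\!]$ and $F=k(\!(\pi)\!)$. Let $X/F$ be a Calabi--Yau variety of dimension $n\geq1$. By this we mean only that $X$ is smooth, projective and geometrically connected, and that $\omega_X\cong\cO_X$.

\begin{definition}
A \emph{minimal model} of $X$ is a normal Gorenstein scheme $\sX$, flat and projective over $R$, with generic fibre $X$ and reduced special fibre $Y$, such that $\omega_{\sX/R}\cong\cO_\sX$ and $(\sX,Y)$ is log canonical. It is \emph{split} if $Y$ is Frobenius split.
\end{definition}

Two questions underlie the study of the reduction of $X$.
\begin{enumerate}
\item Does $X$ have a minimal model after a finite extension of $F$?
\item Does the cohomology of $X$ determine whether such a model can be chosen with a normal and mildly singular special fibre?
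\end{enumerate}
Chiarellotto and Lazda \cite{CL16} describe, in terms of monodromy, the special fibre of a given semistable minimal model of a surface of Kodaira dimension $0$ or of a maximally degenerate Calabi--Yau threefold. They call the complementary question, that of finding the model, the abstract good reduction problem. In this article we solve it in all dimensions for varieties with ordinary reduction, allowing the models to be singular.

The Artin--Schreier sequence shows that $H^n_\et(X_{\Fb},\Q_p)$ has dimension at most one. We call $X$ \emph{ordinary} if it is non-zero. The Galois group then acts on it by the \emph{unit root character} $\chi\colon G_F\to\Z_p^\times$.

\begin{theorem}[Theorems \ref{main} and \ref{nos}]\label{intro}
Let $X/F$ be an ordinary Calabi--Yau variety of dimension $n$.
\begin{enumerate}
\item $X$ has a split minimal model over a finite separable extension of $F$ if and only if $\chi$ is potentially unramified.
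\item Suppose that $k$ is finite. Then $X$ has, over a finite separable extension of $F$, a split minimal model whose special fibre is normal with canonical singularities if and only if $\chi$ is potentially unramified of weight $n$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item If $H^{n-1}(X,\cO_X)=0$, then $X$ is ordinary precisely when Frobenius is non-zero on $H^n(X,\cO_X)$. Nothing is required of the other slopes.
\item The hypothesis of (1) holds whenever the $p$-adic monodromy operator satisfies $N^n\neq0$, as in \cite[\S11]{CL16}; see Corollary \ref{mum}.
\item One should not expect a smooth special fibre in (2). Already over the complex numbers, trivial monodromy does not imply smooth reduction for Calabi--Yau threefolds \cite{CvS}. For surfaces we do obtain a smooth model (Corollary \ref{k3}).
\end{enumerate}
\end{remark}

In residue characteristic $0$, minimal models were constructed by Kulikov and Persson--Pinkham for surfaces \cite{Kul77,PP81} and by Fujino in general \cite{Fuj11}. One starts from a semistable model and runs a minimal model program. In residue characteristic $p$, the second step is available for families of surfaces \cite{Kaw94,TY23} and, for $p>5$ and assuming log resolutions, for families of threefolds \cite{HW23,XX}. The first step is the semistable reduction conjecture. For this reason the good reduction criteria for K3 surfaces in \cite{Mat15,LM18,CLL} either restrict the surface or assume that a suitable model exists. We know of no earlier unconditional result like Theorem \ref{intro} for Calabi--Yau varieties of arbitrary dimension.

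Our proof has two parts. The first finds a divisorial valuation which ought to be a component of the special fibre (\S\S\ref{sat}--\ref{ess}). The unit root class gives a logarithmic Witt form on the special fibre of an alteration. We restrict the weight function of the volume form of $X$, in the sense of \cite{KS06,MN15,Tem16}, to the support of this Witt form, and show that its maximum is zero. The key step is an induction modelled on Siu's proof of the invariance of plurigenera \cite{Siu98}, with Keeler's Frobenius argument for global generation \cite{Kee08} in place of vanishing theorems.

The second part shows that the sections which are integral at this valuation form a finitely generated ring (\S\S\ref{norms}--\ref{fg}). In characteristic $0$ statements of this kind are deduced from the minimal model program; compare \cite{BL26}. We argue directly with the Cartier operator. The main estimate, Proposition \ref{peak}, resembles the partial $C^0$ estimate of Donaldson and Sun \cite{DS14}. Its proof uses the Frobenius approach to the Brian\c con--Skoda theorem \cite{HH90} and the idea of counting a positive proportion of splittings, which comes from the theory of the $F$-signature \cite{AL03}.

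The Frobenius splitting of $X$ is used throughout. We therefore prove nothing in mixed characteristic, or when the reduction is not ordinary. Nor do we show that the models can be made semistable.

\subsection*{Notation and conventions}
We fix an algebraic closure $\Fb$ of $F$, with residue field $\kb$. The letters $q$ and $Q$ denote powers of $p$. We write $C$ for the Cartier operator on forms of top degree over a perfect field, and $C_q=C^e$ for $q=p^e$. If $X$ is ordinary, then $C$ is non-zero on $H^0(X_{\Fb},\omega)$, and we fix a generator $\Omega$ with
\[ C(\Omega)=\Omega. \]
It is defined over an extension of $F$ of degree dividing $p-1$. For $k$ finite, a potentially unramified character has \emph{weight $w$} if, over an extension where it is unramified, it sends geometric Frobenius to a Weil number of weight $w$.

\section{Review of valuations and logarithmic forms}\label{review}

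Let $\mathfrak k$ be an algebraically closed valued field of characteristic $p$, possibly trivially valued, and let $\cK/\mathfrak k$ be a function field of dimension $n$. Valuations $\nu$ of $\cK$ are assumed to extend that of $\mathfrak k$, and may have any rank. The \emph{rational rank} of $\nu$ is the rank $a$ of the quotient of value groups $\Gamma_\nu/\Gamma_{\mathfrak k}$. One calls $\nu$ \emph{Abhyankar} if its residue field $E_\nu$ has transcendence degree $n-a$ over that of $\mathfrak k$.

An Abhyankar valuation admits \emph{standard coordinates} $f=(x_1,\dots,x_a,y_1,\dots,y_{n-a})$: the values of the $x_i$ are a basis of $\Gamma_\nu/\Gamma_{\mathfrak k}$, and the residues $\bar y_j$ are a separating transcendence basis of the finitely generated field $E_\nu$.

\begin{theorem}[\cite{KK05}, Theorem 3.4]\label{kk}
For any standard coordinates $f$, the field $\cK$ lies in the strict henselisation of $\mathfrak k(f)$.
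\end{theorem}

A \emph{symbol} is a form $\dlog f=\dlog f_1\wedge\dots\wedge\dlog f_n$, and a form is \emph{logarithmic} if it is a sum of symbols. We call $f$ \emph{adapted} to $\nu$ if $\dlog f\neq0$ and the derivations $\partial_i$ dual to the $\dlog f_i$ satisfy $\nu(\partial_ih)\geq\nu(h)$ for all $h$. The projections onto the summands of
\[ \cK=\bigoplus_{0\leq J_i<p}\cK^pf^J \]
are polynomials in the $\partial_i$ over $\F_p$. Hence $f$ is adapted if and only if this decomposition is orthogonal for $\nu$. In particular standard coordinates are adapted. Conversely, if $f$ is adapted, iterating the decomposition shows that all monomials $f^J$ are orthogonal over $\mathfrak k$, so that $\nu$ is Abhyankar.

For an adapted $f$ and a form $\eta$ of top degree put
\[ \ord_\nu\eta=\nu(\eta/\dlog f). \]
Every symbol has order $\geq0$, so this does not depend on $f$. If $f=(x,y)$ is standard and $\eta=h\dlog f$ has order $\geq0$, put $\res_\nu\eta=\bar h\dlog\bar y$. This is a form of top degree on $E_\nu$, well defined up to sign. The formula $C(\sum h_J^pf^J\dlog f)=h_0\dlog f$ gives
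\begin{equation}\label{cartier}
\ord_\nu C(\eta)\geq\tfrac1p\ord_\nu\eta,\qquad \res_\nu C(\eta)=C(\res_\nu\eta)\quad\text{if }\ord_\nu\eta\geq0.
\end{equation}

For a field $E$ of characteristic $p$, let $\widehat K_m(E)$ be the $p$-adic completion of its $m$th Milnor $K$-group. It is torsion free, and $\widehat K_m(E)/p^r$ is the group of logarithmic Witt forms of length $r$ \cite{BK86,Izh91}. It vanishes if $E$ has transcendence degree less than $m$ over a perfect field. Taking norms shows that restriction to a finite extension is injective.

For $\nu$ Abhyankar there is a tame symbol $\partial_\nu\colon\widehat K_n(\cK)\to\widehat K_{n-a}(E_\nu)$, whose sign depends on an orientation of $\Gamma_\nu/\Gamma_{\mathfrak k}$. For units $u_j$ it sends $\{x_1,\dots,x_a,u_1,\dots,u_{n-a}\}$ to $\{\bar u_1,\dots,\bar u_{n-a}\}$, and it kills symbols in units and fewer than $a$ of the $x_i$. Modulo $p$ it is $\res_\nu$. It is compatible with composition of valuations, and with finite extensions up to the ramification index. It kills $\{f_1,\dots,f_n\}$ unless the monomials in the $f_i$ are orthogonal over $\mathfrak k$, as one sees after a monomial change of the $f_i$.

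\begin{definition}
Let $X$ be ordinary. A valuation $v$ of $\Fb(X)$ is \emph{essential} if it is Abhyankar of rational rank $0$ and $\ord_v\Omega=0$.
\end{definition}

By \eqref{cartier} we have $\ord_\nu\Omega\geq0$ for every Abhyankar valuation $\nu$ of $\Fb(X)$.

\section{Saturable forms}\label{sat}

In this section $E$ is a function field of dimension $m$ over the trivially valued field $\kb$, and all forms have degree $m$. A \emph{pole} of a logarithmic form $\omega$ is an Abhyankar valuation $\nu$ of rank one with $\ord_\nu\omega=0$.

\begin{lemma}\label{kahler}
Let $\omega$ be logarithmic, and let $\mu$ be a non-trivial valuation whose rank one coarsening $\nu$ is not a pole of $\omega$. Then $\omega$ is a sum of forms $a_0\,da_1\wedge\dots\wedge da_m$ with all $a_i\in\cO_\mu$.
\end{lemma}

\begin{proof}
Let $\mathfrak p\subset\cO_\mu$ be the maximal ideal of $\cO_\nu$. We claim that $\omega$ is $a$ times a symbol for some $a\in\mathfrak p$. Write $\omega$ as a sum of symbols and let $\dlog f$ be one of them of which the others are $\cO_\nu$-multiples. If the claim fails, then $\omega/\dlog f$ is a unit and every symbol lies in $\cO_\nu\dlog f$. Thus $f$ is adapted to $\nu$ and $\nu$ is a pole, a contradiction.

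If $\Gamma_\nu$ is dense in $\R$, then $E^\times$ is generated by the elements $h$ with $0<\nu(h)<\nu(a)/m$. For such elements
\[ a\dlog h_1\wedge\dots\wedge\dlog h_m=\frac a{h_1\cdots h_m}\,dh_1\wedge\dots\wedge dh_m \]
has the required form.

If $\Gamma_\nu$ is discrete, then $E^\times$ is generated by a uniformiser $t$ and by $\cO_\mu\setminus\mathfrak p$. The same formula deals with symbols whose entries lie in $\cO_\mu\setminus\mathfrak p$. For a symbol with entries $t,h_2,\dots,h_m$, choose $s\in\cO_\mu\setminus\mathfrak p$ with $sa/(th_2\cdots h_m)\in\cO_\mu$, write $\dlog t=\dlog(t/s)+\dlog s$, and apply the formula to both terms.
\end{proof}

\begin{lemma}\label{test}
Let $V$ be a normal variety with function field $E$, and $\mathfrak c$ a non-zero fractional ideal sheaf. For all large $q$, the sheaf $C_q(\mathfrak c\,\omega_V)$ contains the image of $\Omega^m_V$.
\end{lemma}

\begin{proof}
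We may assume that $V$ is affine. The image of $\Omega_V^m$ is generated by finitely many forms $dy=dy_1\wedge\dots\wedge dy_m$ for which $y\colon V\to\mathbb A^m$ is finite and separable: take general linear projections. Choose $0\neq c\in\mathfrak c\cap\kb[y]$ and let $y^J$ be a monomial of maximal degree in $c$. For large $q$, the form $C_q(c\,y^{-J}(y_1\cdots y_m)^{q-1}dy)$ is a non-zero constant multiple of $dy$.
\end{proof}

\begin{definition}
A non-zero form $\theta$ is \emph{saturable} if, for every finite subset of $E$, there are finite dimensional subspaces $B_j\subset E$, $j\geq1$, such that $B_1$ contains the subset and
\[ B_iB_j\subset B_{i+j},\qquad C(B_{pj}\theta)\subset B_j\theta. \]
\end{definition}

\begin{proposition}\label{siu}
Let $\theta$ be saturable, and let $\omega$ be a non-zero logarithmic form. If $\ord_\nu\theta<0$ for every pole $\nu$ of $\omega$, then $\theta$ is a constant multiple of $\omega$.
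\end{proposition}

\begin{proof}
Suppose that $g=\omega/\theta$ is not constant. Every pole $\nu$ of $\omega$ has $\nu(g)>0$. Hence Lemma \ref{kahler} applies to each valuation $\mu$ with $\mu(g)<0$. These $\mu$ form a quasi-compact subset of the Zariski--Riemann space, so finitely many of the expressions given by the lemma suffice for all of them. Choose a normal projective model $V$ of $E$ on which $g$, and all the functions in these expressions, define morphisms to $\mathbb P^1$. Then $\omega$ lies in the image of $\Omega^m_V$ near the nef divisor $D=g^*(\infty)$.

Let $H$ be an effective very ample divisor, and put $\cM_j=\cO_V((m+1)H+jD)$. Choose spaces $B_j$ as in the definition with $H^0(\cM_0)\subset B_1$, and let $\mathfrak b=B_1\cO_V$. We show by induction that $\cM_j\subset\mathfrak b$ for all $j\geq0$. This is absurd, since $\mathfrak b$ is coherent.

Assume that $\cM=\cM_j\subset\mathfrak b$. Pulling back to the normalised blow-up of $\mathfrak b$, we see that $\bigoplus_iH^0(\cM^i)$ is integral over the graded algebra generated by $B_1$. It also lies in the fraction field of that algebra, because $\cM_0$ is very ample. Take a homogeneous element of the conductor, and embed $\omega_V\theta^{-1}$ in a power of $\cM$. This gives $c\in E^\times$ and $i_0$ such that
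\[ c\,H^0(\omega_V\otimes\cM^{q-i_0})\subset B_q\theta\qquad\text{for all large }q. \]
Since $\cM(-iH)$ is ample for $i\leq m$, Serre vanishing shows that the pushforward of $\omega_V\otimes\cM^{q-i_0}$ by the $q$-power Frobenius is $0$-regular with respect to $H$ for large $q$. It is therefore globally generated. Applying $C_q$, we find that
\[ \cM\cdot C_q(c\,\cM^{-i_0}\omega_V)\subset\mathfrak b\,\theta. \]
By Lemma \ref{test} the left hand side contains $\cM\omega=g\cM\theta$ near $D$. Thus $\cM_{j+1}\subset\mathfrak b$ near $D$. Away from $D$ we have $\cM_{j+1}=\cM_0$.
\end{proof}

\section{Unit roots and essential valuations}\label{ess}

Throughout this section $X$ is ordinary and $\chi$ is potentially unramified. We put $\cK=\Fb(X)$. Since we are only looking for valuations of $\cK$, we may replace $F$ by any finite extension. In particular we assume that $\chi$ is unramified.

After such an extension there are a strictly semistable projective $R$-scheme $\sX'$ with geometrically connected generic fibre $X'$, a finite group $G$ acting on $\sX'$ over $R$, and a $G$-invariant alteration $X'\to X$, such that $\cK'=\Fb(X')$ has $\cK'^G$ purely inseparable over $\cK$. Indeed, \cite[Theorem 5.9]{dJ97} gives such an alteration which is an iterated nodal curve, and hence log smooth. One then subdivides equivariantly, by applying the combinatorial semistable reduction theorem of \cite{KKMS} to the quotient by $G$ of the barycentric subdivision.

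Let $Y'$ be the geometric special fibre of $\sX'$. Let $W_r\omega^n_{\log}$ be the \'etale subsheaf of the Hyodo--Kato sheaf $W_r\omega^n_{Y'}$ generated by symbols of sections of the log structure.

\begin{lemma}\label{gamma}
There is a non-zero $G$-invariant element $\gamma\in\varprojlim_rH^0(Y',W_r\omega^n_{\log})$. If $k$ is finite, we may assume that $\mathrm{Gal}(\kb/k)$ acts on $\gamma$ by $\chi^{-1}$.
\end{lemma}

\begin{proof}
Extend scalars to $\kb(\!(\pi)\!)$. Let $\cE^\dagger$, $\cE$ and $\cR$ be the bounded Robba ring, its completion and the Robba ring. Put $M=H^n_\rig(X'/\cE^\dagger)$, and let $D$ be the $n$th rational log-crystalline cohomology of $Y'$. By \cite{LP16} (see also \cite[\S2]{CL16}), $M\otimes\cE$ is the crystalline cohomology of $X'$, and there is a functorial isomorphism $M\otimes\cR\cong D\otimes\cR$.

Over an algebraically closed field, $p$-adic \'etale cohomology is the part of rational crystalline cohomology fixed by $\varphi$ \cite{Ill79}. Pullback to $X'$ is injective by Poincar\'e duality. A generator of $H^n_\et(X_{\Fb},\Q_p)$ thus gives a non-zero $G$-invariant vector $\alpha=\varphi(\alpha)$. As $\chi$ is unramified, $\alpha$ is defined over the Witt vectors of the perfection of $\kb(\!(\pi)\!)$. The crystalline lattice is stable under $\varphi$, so the equations $\alpha=\varphi^j(\alpha)$, $j\to\infty$, show that $\alpha\in M\otimes\cE$ and $\nabla\alpha=0$.

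The functor $-\otimes\cE$ is fully faithful on $(\varphi,\nabla)$-modules over $\cE^\dagger$ \cite[Theorem 5.1]{Ked04}. Hence $\alpha\in M$, and it defines an element of $(D^{\varphi=1})^G$. By Poincar\'e duality the dual of this space is $(D^{\varphi=p^n})^G$, and
\[ D^{\varphi=p^n}=\Big(\varprojlim_rH^0(Y',W_r\omega^n_{\log})\Big)\otimes\Q \]
by \cite{HK94,Lor02}. All these identifications are Galois equivariant.
\end{proof}

Let $\Delta$ be the dual complex of $Y'$. A simplex $\sigma$ of dimension $e$ corresponds to a stratum $Z_\sigma$, along which $\sX'$ has an equation $t_0\cdots t_e=\pi$. Let $w=(w_0,\dots,w_e)$, with $w_i\geq0$ and $\sum w_i=1$, be a point of $\sigma$ with coordinates in an ordered $\Q$-vector space containing $\Q$. It defines a monomial valuation of $\cK'$ with $w(t_i)=w_i$. This valuation and its restriction to $\cK$ are Abhyankar, and we put
\[ A(w)=\ord_{w|_\cK}\Omega. \]
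The order is computed on $X$ and not on $X'$, where $\Omega$ may pull back to zero.

\begin{lemma}\label{pl}
Each simplex is a finite union of rational polytopes, on each of which $A$ is given by an affine function with rational coefficients. The same functions compute $A$ at points with coordinates in any ordered $\Q$-vector space containing $\Q$.
\end{lemma}

\begin{proof}
Over a finite extension of $F$, any $h\in\cK'^\times$ is a quotient of finite sums of unit multiples of monomials. Hence $w\mapsto w(h)$ is continuous and piecewise affine over $\Q$, and the leading term of $h$ is constant on each cell of a finite rational decomposition of $\sigma$.

Fix a point $w$ and standard coordinates $f$ for $w|_\cK$. By Theorem \ref{kk} and the local structure of \'etale maps, we have $\cK=\Fb(f)(z)$, where $z$ is a root of a monic polynomial $P$ over $\Fb(f)$ with $w$-integral coefficients and $w(P'(z))=0$. Consider the points $w'$ at which these conditions on $P$ still hold and the monomials $f^J$ are still orthogonal over $\Fb$. Orthogonality is a closed condition, and it depends only on the leading terms of the $f_i$. These points therefore form a finite union of rational polytopes.

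At such a point the derivations $\partial_i$ do not decrease values on $\Fb(f)$, and hence not on its unramified extension $\cK$. So $f$ is adapted and $A(w')=w'(\Omega/\dlog f)$. We have covered the points of $\sigma$ over every ordered $\Q$-vector space by sets of this kind. By the compactness theorem of first order logic, finitely many of them suffice.
\end{proof}

Let $\gamma_\sigma\in\widehat K_{n-e}(\kb(Z_\sigma))$ be the Poincar\'e residue of $\gamma$ along $Z_\sigma$ \cite{Mok93}. If $\sigma$ is a face of $\tau$, then $\gamma_\tau$ is an iterated residue of $\gamma_\sigma$. Moreover $\gamma$ is determined by its restriction to the generic points of $Y'$. So the simplices with $\gamma_\sigma\neq0$ form a non-empty subcomplex $\Sigma\subset\Delta$.

Let $w$ be an interior point of $\sigma$, of rational rank $a$. Its residue field is $E'_w=\kb(Z_\sigma)(z_1,\dots,z_{e-a})$, where the $z_i$ are residues of monomials. Applying $\partial_w$ to local expressions for $\gamma$ as a sum of symbols gives
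\[ \gamma_w=\pm\{z_1,\dots,z_{e-a}\}\cdot\gamma_\sigma\in\widehat K_{n-a}(E'_w). \]
This is non-zero exactly when $w\in\Sigma$.

\begin{lemma}\label{directions}
Let $w\in\Sigma$ be a real point, and let $\nu'$ be an Abhyankar valuation of $E'_w/\kb$ with $\partial_{\nu'}\gamma_w\neq0$. Then the composite $\tilde w$ of $w$ and $\nu'$ is the monomial valuation attached to a point of a simplex of $\Sigma$.
\end{lemma}

\begin{proof}
Let $\zeta\in Y'$ be the centre of $\tilde w$. Let $Z_\tau$ be the smallest stratum containing it, and put $e=\dim\tau$. Choose $r$ with $\partial_{\nu'}\gamma_w\not\equiv0\bmod p^r$. \'Etale locally at $\zeta$, the form $\gamma\bmod p^r$ is a sum of symbols in $t_1,\dots,t_e$ and units. One of these symbols is not killed by $\partial_{\tilde w}$, so the monomials in its entries are orthogonal. The residues of the units lie in a field of transcendence degree at most $n-e$. It follows that all of $t_1,\dots,t_e$ occur, that $\zeta$ is the generic point of $Z_\tau$, and that $\tilde w$ is monomial. Finally $\gamma_{\tilde w}=\pm\partial_{\nu'}\gamma_w\neq0$, so $\tau\subset\Sigma$.
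\end{proof}

\begin{proposition}\label{exist}
The function $A$ vanishes on $\Sigma$. In particular essential valuations exist, and there are infinitely many if $\dim\Sigma>0$. If $\dim\Sigma=0$, there is an essential valuation $v$ such that $\res_v\Omega$ is regular on every normal model of $E_v$.
\end{proposition}

\begin{proof}
By Lemma \ref{pl}, the function $A$ attains a maximum $b\in\Q$ on the real points of $\Sigma$. Among the points where it does so, choose $w$ of largest rational rank $a$. Let $E$ be the residue field of $w|_\cK$, and put
\[ \theta=\res_{w|_\cK}(\pi^{-b}\Omega)\neq0. \]
This form is saturable. Indeed, for an effective divisor $L$ on $X_{\Fb}$, let $B_j$ consist of the residues of the $w$-integral elements of $H^0(X_{\Fb},jL)$. Then $\dim B_j\leq h^0(jL)$, and $B_1$ contains any given finite set if $L$ is large. Since $\Omega$ vanishes nowhere, \eqref{cartier} gives $C(B_{pj}\theta)\subset B_j\theta$.

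The extension $E'_w/E$ is normal, and its automorphisms come from the stabiliser of $w$ in $G$. This stabiliser acts trivially on $\Gamma_w$ and so fixes $\gamma_w$. The norm of $\gamma_w$ to $E$ therefore restricts to $[E_w':E]\gamma_w\neq0$. Divide this norm by the largest possible power of $p$. We obtain $\hat\omega\in\widehat K_{n-a}(E)$, whose reduction modulo $p$ is a non-zero logarithmic form $\omega$.

Let $\nu$ be a pole of $\omega$, and extend it to a valuation $\nu'$ of $E'_w$. Then $\partial_\nu\hat\omega\neq0$, and hence $\partial_{\nu'}\gamma_w\neq0$. By Lemma \ref{directions}, the composite $\tilde w$ is a point of $\Sigma$. Let $(x,y)$ be standard coordinates for $w|_\cK$. Embed the value group of $\tilde w$ in $\R+\epsilon\R$, with $\epsilon$ a positive infinitesimal, in such a way that $\tilde w$ agrees with $w$ on $\pi$ and the $x_i$, and $\tilde w(h)=\epsilon\nu'(\bar h)$ for $w$-units $h$. Then $\tilde w=w+\epsilon u$ for a real vector $u$, and
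\[ A(w+\epsilon u)=b+\epsilon\ord_\nu\theta. \]
By Lemma \ref{pl}, for all small real $\epsilon>0$ the point $w+\epsilon u$ lies in $\Sigma$ and satisfies the same formula. For all but countably many $\epsilon$ its rational rank is that of $\tilde w$, which exceeds $a$. The choice of $w$ now forces $\ord_\nu\theta<0$.

By Proposition \ref{siu}, the form $\theta$ is a constant multiple of $\omega$. Logarithmic forms are fixed by $C$, so $C(\theta)\neq0$. By \eqref{cartier}, the form $C(\pi^{-b}\Omega)=\pi^{-b/p}\Omega$ has order zero at $w|_\cK$. Hence $b=0$. As $A\geq0$, it vanishes on $\Sigma$.

Every rational point of $\Sigma$ thus restricts to an essential valuation, and restriction from $\cK'$ to $\cK$ has finite fibres. If $\dim\Sigma=0$, then $v=w|_\cK$ is essential and the argument above shows that $\omega$ has no poles. So $\theta=\res_v\Omega$ is regular along every prime divisor of every normal model of $E$.
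\end{proof}

\begin{lemma}\label{weight}
If $k$ is finite, then $\chi$ has weight $n-\dim\Sigma$.
\end{lemma}

\begin{proof}
Let $\tau$ be a simplex of $\Sigma$ of maximal dimension, and put $m=n-\dim\tau$. We may assume that $Z_\tau$ and the components containing it are defined over $k$. The class $\gamma_\tau$ has no residues on the smooth projective variety $Z_\tau$. By \cite{GS88} it is a global logarithmic Witt form, that is, a non-zero element of $H^m_{\mathrm{cris}}(Z_\tau)_\Q^{\varphi=p^m}$. By duality $\chi$ occurs in $H^m_{\mathrm{cris}}(Z_\tau)_\Q^{\varphi=1}$, which has weight $m$ by \cite{KM74}.
\end{proof}

\section{Norms on the section ring}\label{norms}

Let $X$ be ordinary, and fix a finite non-empty set $\mathcal V$ of essential valuations. The separable closure of $F$ is dense in $\Fb$, so each $v\in\mathcal V$ has standard coordinates $f$ defined over it. Strict henselisations commute with purely inseparable extensions. Hence, by Theorem \ref{kk}, after a finite separable extension of $F$ we may assume that $F(X)$ is unramified over $F(f)$ at $v$, with geometrically integral residue field. We also assume that $\Omega$ is defined over $F$ and that the elements of $\mathcal V$ remain distinct on $F(X)$. With the normalisation $v(\pi)=1$, each $v$ takes integer values on $F(X)$.

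Let $L$ be a very ample line bundle, and choose a non-zero rational section $\sigma_v$ of $L$ for each $v\in\mathcal V$. Put $S_m=H^0(X,L^m)$ and
\[ \|s\|=\max_{v\in\mathcal V}\ee^{-v(s/\sigma_v^m)}\quad(s\in S_m),\qquad S^\circ=\bigoplus_{m\geq0}\{s\in S_m:\|s\|\leq1\}. \]
Each $S_m^\circ$ is an $R$-lattice in $S_m$.

\begin{lemma}\label{izumi}
Let $S'\subset S^\circ$ be the integral closure of $R[S_1^\circ]$ in $S=\bigoplus S_m$. There is an integer $B$ with $\pi^{Bm}S_m^\circ\subset S'_m$ for all $m$.
\end{lemma}

\begin{proof}
The ring $S'$ is normal and of finite type over $R$, so it is analytically irreducible at $\mathfrak n=(\pi,S'_{>0})$. Consider the graded valuations given by $\mathcal V$ and by the minimal primes of $\pi S'$, normalised so that $\pi$ has value $1$. After adding the degree, they become divisorial valuations centred at $\mathfrak n$. By Izumi's theorem \cite{Ree89}, each of these is bounded on $S'$ by a constant multiple of any other. If $s\in S'_m\setminus\pi S'_m$ with $m\geq1$, then $s$ has value less than $1$ at some minimal prime of $\pi S'$. Hence $v(s/\sigma_v^m)\leq Bm$ for all $v\in\mathcal V$, with $B$ independent of $s$ and $m$.
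\end{proof}

Fix an algebraically closed, spherically complete extension $\KK$ of $\Fb$, with $|\pi|=\ee^{-1}$ and $|\KK^\times|=\R_{>0}$. We take it so large that $X(\KK)$ surjects onto the Berkovich space $X^{\mathrm{an}}$. Let $\cO$ be its valuation ring. Each $v\in\mathcal V$ extends to $\KK(X)$ as the tensor product norm, with the same standard coordinates. The resulting norm on $S_m\otimes\KK$ has unit ball $S_m^\circ\otimes\cO$.

Let $\bS=\bigoplus_\lambda\bS_\lambda$ be the perfection of $S\otimes\KK$. Here and below, degrees lie in $\Z[1/p]$. The norm extends to $\bS$ by $\|f^{1/p}\|=\|f\|^{1/p}$, and we write $\bS^\circ_\lambda$ for the unit ball in degree $\lambda$. An element has \emph{level $q$} if its $q$th power lies in $S\otimes\KK$.

For $f$ of level $q$ and integer degree $m$, define $T(f)\in S_m\otimes\KK$ by
\[ T(f)\,\Omega=C_q(f^q\,\Omega). \]
Since $C(\Omega)=\Omega$, this is independent of $q$ and $T(1)=1$. The same formula defines $T$ on the perfection of any local ring of $X_\KK$. For degrees in $Q^{-1}\Z$ put $T_Q(f)=T(f^Q)^{1/Q}$. This is a projection onto the elements of level $Q$, it is linear over them, and $T\circ T_Q=T$. As the elements of $\mathcal V$ are essential, \eqref{cartier} gives
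\begin{equation}\label{contract}
\|T_Q(f)\|\leq\|f\|.
\end{equation}

For $x\in X(\KK)$ choose a local generator $\sigma$ of $L$, scaled so that
\begin{equation}\label{normalise}
\sup_{f\in\bS_\lambda^\circ}|(f/\sigma^\lambda)(x)|=1\qquad\text{for all }\lambda>0,
\end{equation}
and put $|f|(x)=|(f/\sigma^\lambda)(x)|$. Such a scaling exists: the supremum is finite by Lemma \ref{izumi}, and its $\lambda$th root is independent of $\lambda$, as one sees by taking fractional powers and multiplying by small powers of an element of $S_1^\circ$.

We say that a finite set $U\subset\bS^\circ_\mu$, $\mu>0$, has \emph{loss at most $\ell$} if
\[ \max_{u\in U}|u|(x)\geq\ee^{-\ell}\qquad\text{for all }x\in X(\KK). \]
By Lemma \ref{izumi}, a set without common zeros has finite loss. We can always replace such a set by $n+1$ general $\cO$-linear combinations without changing $\max|u|$. Indeed, the reductions of the points $(u(x))_{u\in U}$ of projective space lie in a subvariety of dimension at most $n$. We can also arrange that each of these combinations attains the maximum at one given point.

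For the rest of this section and the next, put $d=2n+1$.

\begin{lemma}\label{dual}
There are $c_1,\dots,c_r\in S_d^\circ\otimes\cO$ without common zeros, with the following property. For each $c=c_i$ and each $q$, there are $q^n$ elements $\xi_a\in\bS_n^\circ$ and $q^n$ elements $\xi_a^*\in\bS_{n+1}^\circ$, all of level $q$, such that
\[ T(\xi_a^*\xi_b)=\delta_{ab}\,c. \]
\end{lemma}

\begin{proof}
Given a point, choose $y_0,\dots,y_n\in S_1\otimes\KK$ such that $y_0$ does not vanish there and the $z_i=y_i/y_0$ are \'etale coordinates. Write $dz_1\wedge\dots\wedge dz_n=J\Omega$. Then $y_0^{n+1}J\in S_{n+1}\otimes\KK$. After scaling the $y_i$ by a common constant, this section and the $y_i$ have norm at most $1$. For $a\in\{0,\dots,q-1\}^n$ put
\[ \xi_a=y_0^nz^{a/q},\qquad\xi_a^*=y_0^{n+1}\big(J\,z^{-a}(z_1\cdots z_n)^{q-1}\big)^{1/q},\qquad c=y_0^{2n+1}J. \]
These are monomials with non-negative exponents in the $y_i$ and $y_0^{n+1}J$. The identity follows from the formula for $C_q$ on monomials. Finitely many of the open sets $c\neq0$ cover $X_\KK$.
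\end{proof}

Let $\ell_0$ be a bound for the loss of $\{c_1,\dots,c_r\}$.

\begin{lemma}\label{ot}
For every integer $j\geq n+2$, a basis of $S_j^\circ$ has loss at most $\ell_0$. For $s\in S_m$, the function $|s|$ descends to a continuous function on $X^{\mathrm{an}}$.
\end{lemma}

\begin{proof}
If $f\in\bS^\circ_{j-n-1}$ has level $q$, then $cf=\sum_aT(\xi_a^*f)\xi_a$, because the $z^{a/q}$ are a basis of $\KK(X)^{1/q}$ over $\KK(X)$. By \eqref{contract} we get $|c|(x)\,|f|(x)\leq\max_{s\in S_j^\circ}|s|(x)$. Now take the supremum over $f$ and the maximum over $c$. It follows that our metric on $L$ is the uniform limit of the continuous metrics defined by the lattices $S_j^\circ$.
\end{proof}

\begin{lemma}\label{monomial}
Suppose that $\{u_0,\dots,u_n\}\subset\bS_\mu^\circ$ has loss at most $\ell$, and let $\epsilon>0$. Every $f\in\bS^\circ_\lambda$ is a finite sum $\sum u^Jg_J$ with $J\in\Z[1/p]_{\geq0}^{n+1}$, $\deg g_J\leq\epsilon$ and $\|g_J\|\leq\ee^{\ell\lambda/\mu+\epsilon}$.
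\end{lemma}

\begin{proof}
Raising to a power of $p$, we may assume that $f$ and the $u_i$ have level $1$. Then $S\otimes\KK$ is finite over the polynomial ring $\KK[u]$. Let $z$ be $f$ times a constant of absolute value $\ee^{-\ell\lambda/\mu}$. At every $\KK$-point of $\operatorname{Spec}(S\otimes\KK)$ where all $|u_i|\leq1$, we have $|z|\leq1$. The coefficients of the minimal polynomial of $z$ over $\KK[u]$ are thus bounded by $1$ on the unit polydisc, and so lie in $\cO[u]$.

All powers of $z$ therefore lie in one finite $\cO[u]$-module, which we may take to have homogeneous generators. Express $z^q$ in terms of these generators and take $q$th roots, with $q$ large.
\end{proof}

\begin{lemma}\label{skoda}
Suppose that $U\subset\bS_\mu^\circ$ has loss at most $\ell$. Let $\lambda>(n+2)\mu$ and $\epsilon>0$. Every $f\in\bS_\lambda^\circ$ can be written as $\sum_{u\in U}ug_u$ with $\|g_u\|\leq\ee^{(n+2)\ell+\epsilon}$.
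\end{lemma}

\begin{proof}
We may assume that $U$ has $n+1$ elements. First apply Lemma \ref{monomial} to $n+1$ general elements of $S_j^\circ\otimes\cO$, where $j$ is a large power of $p$. By Lemma \ref{ot}, this writes $f$ as a sum of products $f'f''$, where $f'\in\bS^\circ_{(n+2)\mu}$ is a fractional monomial and $\|f''\|$ exceeds $1$ by as little as we like. Now apply Lemma \ref{monomial} to $U$ and $f'$. Every exponent $J$ that occurs has $\sum J_i>n+1$, so some $J_i\geq1$.
\end{proof}

\section{Finite generation}\label{fg}

We keep the notation of \S\ref{norms}. Lemma \ref{ot} gives sections whose size at a given point is bounded below. We need the size to be arbitrarily close to $1$.

\begin{proposition}\label{peak}
For every $x\in X(\KK)$ we have $\sup\{|s|(x):s\in S_m^\circ,\ m\geq1\}=1$.
\end{proposition}

Fix $x$, with its generator $\sigma$ of $L$ and its local ring $(\cO_x,\mathfrak m_x)$ on $X_\KK$. Put
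\[ \mathcal A_q=\cO_x^{1/q}/\mathfrak m_x\cO_x^{1/q},\qquad\mathcal A=\bigcup_q\mathcal A_q. \]
Thus $\mathcal A_q$ is a local $\KK$-algebra of dimension $q^n$. We have induced maps $T\colon\mathcal A\to\KK$ and $T_Q\colon\mathcal A\to\mathcal A_Q$. We map $\bS_\lambda$ to $\mathcal A$ by $f\mapsto f/\sigma^\lambda$, and use the same letter for an element and its image.

By Lemma \ref{dual}, the pairing $T(ab)$ is perfect on $\mathcal A_q$, and $\bS_\lambda\to\mathcal A$ is surjective for $\lambda\geq n$. For such $\lambda$ let $\|\cdot\|_\lambda$ be the quotient seminorm. By \eqref{contract} and \eqref{normalise},
\begin{equation}\label{pairing}
|T(ab)|\leq\|a\|_\lambda\|b\|_\mu\qquad\text{if }\lambda+\mu\in\Z.
\end{equation}
Hence $\|\cdot\|_\lambda$ is a norm. Let $\Lambda_\lambda\subset\mathcal A_q$ be its unit ball, with $q$ understood. By the choice of $\KK$ it is a lattice, that is, a free $\cO$-module of rank $q^n$.

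For a lattice $P\subset\mathcal A_q$ with basis $(e_i)$, put $\mathrm{vol}(P)=\frac12q^{-n}\log|\det T(e_ie_j)|$. For $P\subset P'$ put $[P':P]=\mathrm{vol}(P')-\mathrm{vol}(P)$. This is $q^{-n}$ times the length of $P'/P$, where $\cO/\beta$ has length $-\log|\beta|$. Since $\mathcal A_q$ is local, any $u\in\bS_\mu$ of level $q$ with $u(x)\neq0$ satisfies
\begin{equation}\label{det}
\mathrm{vol}(uP)=\mathrm{vol}(P)+\log|u|(x).
\end{equation}
Fix a non-principal ultrafilter on the powers of $p$, and let $V(\lambda)$ be the limit of $\mathrm{vol}(\Lambda_\lambda)$ along it.

\begin{lemma}\label{volume}
The function $V$ is bounded and non-decreasing for $\lambda\geq n$.
\end{lemma}

\begin{proof}
For $u\in\bS^\circ_\mu$ and large $q$ we have $u\Lambda_\lambda\subset\Lambda_{\lambda+\mu}$. So $V$ is non-decreasing, by \eqref{det} and \eqref{normalise}. For integers $m\geq n$ we have $\mathrm{vol}(\Lambda_m)\leq0$ by \eqref{pairing}. Finally, Lemma \ref{dual} gives $\mathrm{vol}(\Lambda_n)+\mathrm{vol}(\Lambda_{n+1})\geq-\ell_0$.
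\end{proof}

We next introduce a substitute for sections of negative degree. For $a\in\mathcal A$ and $\rho\in\Z[1/p]$ of either sign, put
\[ N_\rho(a)=\limsup_{\mu\to\infty}\ \sup_{0\neq b\in\mathcal A}\frac{\|ab\|_{\mu+\rho}}{\|b\|_\mu}. \]
These functions are ultrametric. They satisfy $N_{\rho+\rho'}(aa')\leq N_\rho(a)N_{\rho'}(a')$, and $N_\lambda(f)\leq\|f\|$ for $f\in\bS_\lambda$. If $U\subset\bS_\mu^\circ$ has loss at most $\ell$ and $\mu+\rho\geq n$, then Lemma \ref{skoda} gives
\begin{equation}\label{mult}
N_\rho(a)\leq\ee^{(n+2)\ell}\max_{u\in U}\|au\|_{\mu+\rho}.
\end{equation}
Take for $U$ the $Q$th roots of a basis of $S^\circ_{Q\mu}$, with $\mu$ a large integer. Then $T_Q(a)u=T_Q(au)$ for $u\in U$. From \eqref{contract} and Lemma \ref{ot} we get
\begin{equation}\label{project}
N_\rho(T_Qa)\leq\ee^{(n+2)\ell_0/Q}N_\rho(a)\qquad\text{for }\rho\in Q^{-1}\Z.
\end{equation}

In what follows, the constants implied by $O(1/Q)$ depend only on $n$, $r$ and $\ell_0$. For $q\geq Q$, apply Lemma \ref{dual} to $c_i$ at level $q/Q$ and take $Q$th roots. This gives $(q/Q)^n$ pairs of elements of level $q$,
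\begin{equation}\label{box}
\zeta_a\in\bS^\circ_{n/Q},\qquad\zeta_a^*\in\bS^\circ_{(n+1)/Q},\qquad T_Q(\zeta_a^*\zeta_b)=\delta_{ab}\,c_i^{1/Q}.
\end{equation}

\begin{lemma}\label{corona}
For every $Q$ there are $h_1,\dots,h_r\in\mathcal A_Q$ with
\[ \sum_ic_i^{1/Q}h_i=1,\qquad N_{-d/Q}(h_i)\leq\ee^{O(1/Q)}. \]
\end{lemma}

\begin{proof}
Put $\rho=(n-2d)/Q$, and choose $\eta>0$ with $rn(n+1)\eta\leq Q^{-n-1}$. By Lemma \ref{volume} there is a power $\lambda>2d(n+2)$ of $p$ such that $\sup V-V(\lambda+\rho)<\eta$. Take $n+1$ general elements of $S^\circ_j\otimes\cO$, for a large power $j$ of $p$, and raise them to the power $\lambda/j$. By Lemma \ref{ot} this gives a set $\{u_0,\dots,u_n\}\subset\bS^\circ_\lambda$ of loss at most $\eta$, with $|u_l|(x)\geq\ee^{-\eta}$ for every $l$.

By \eqref{det}, for a suitable large $q$ each of the lattices $P_l=u_l^{-1}\Lambda_{\lambda+\rho}$ has index at most $(n+1)\eta$ in $(u_0\cdots u_n)^{-1}\Lambda_{(n+1)\lambda+\rho}$. Their intersection $P$ therefore satisfies
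\[ [P_0:P]\leq n(n+1)\eta. \]
By \eqref{mult}, every $a\in P$ has $N_\rho(a)\leq\ee^{O(1/Q)}$.

Fix $i$, with its elements \eqref{box}. Divide $u_0\zeta_a$ by $c_1^{2/Q},\dots,c_r^{2/Q}$ using Lemma \ref{skoda}, and apply $T_q$ to the resulting identity. We find that
\[ \beta\zeta_a\in\sum_lc_l^{2/Q}P_0\qquad\text{for all }a, \]
for some $\beta\in\KK$ with $|\beta|=\ee^{-O(1/Q)}$. The quotient of the right hand side by $\sum_lc_l^{2/Q}P$ has length at most $rn(n+1)\eta\,q^n\leq(q/Q)^n/Q$. The elements $\beta\zeta_a$ define a map to this quotient from a free module of rank $(q/Q)^n$. By the theory of elementary divisors, its kernel contains a vector $(\beta_a)$ with $|\beta_b|\geq\ee^{-1/Q}$ for some $b$. Thus
\[ \beta\sum_a\beta_a\zeta_a\in\sum_lc_l^{2/Q}P. \]
Multiply by $\zeta_b^*/(\beta\beta_b)$ and apply $T_Q$. Since $\rho+(n+1)/Q=-d/Q$, \eqref{project} and \eqref{box} give
\[ c_i^{1/Q}=\sum_lc_l^{2/Q}h_{il},\qquad h_{il}\in\mathcal A_Q,\quad N_{-d/Q}(h_{il})\leq\ee^{O(1/Q)}. \]

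The matrix $H=(c_l^{1/Q}h_{il})_{i,l}$ thus fixes the vector $(c_i^{1/Q})_i$, one of whose entries is a unit of $\mathcal A_Q$. So $\det(1-H)=0$. Expanding the determinant gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{peak}]
Write the supremum as $\ee^{-\delta}$, and fix $Q$. Apply $T$ to the identity of Lemma \ref{corona}. Since $T(1)=1$, there is an $i$ such that $\beta=T(c_i^{1/Q}h_i)$ has $|\beta|\geq1$. Put $h=h_i$. As $h\in\mathcal A_Q$, for every $q\geq Q$ the elements \eqref{box} satisfy
\begin{equation}\label{thick}
T(\zeta_a\zeta_b^*h)=\beta\,\delta_{ab}.
\end{equation}
Fix an integer $\mu\geq2n$ so large that multiplication by $h$, from $\|\cdot\|_{\mu+(n+1)/Q}$ to $\|\cdot\|_{\mu-n/Q}$, has norm at most $\ee^{O(1/Q)}$. Let $u\in\bS_\mu^\circ$ be any element with $u(x)\neq0$, and choose $q\geq Q$ so that $u$ has level $q$.

The submodule $\sum_m\Lambda_{m-n/Q}$ of $\mathcal A_q$, where $m$ runs over the integers $\geq2n$, is bounded by \eqref{pairing}. Let $\Lambda$ be the unit ball of the norm that it defines. Then $u\Lambda\subset\Lambda$. Consider the map
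\[ \mathcal A_q\longrightarrow\KK^{(q/Q)^n},\qquad z\longmapsto\big(T(\zeta_az)\big)_a. \]
By \eqref{contract} and the definition of $\delta$, it sends $\Lambda$ into the ball of radius $\ee^{-\delta}$. On the other hand $\|u\zeta_b^*h\|_{\mu-n/Q}\leq\ee^{O(1/Q)}$. So by \eqref{thick} the image of $u^{-1}\Lambda$ contains the ball of radius $\ee^{-O(1/Q)}$. Comparing lengths and using \eqref{det}, we get
\[ -\log|u|(x)=[u^{-1}\Lambda:\Lambda]\geq Q^{-n}\big(\delta-O(1/Q)\big). \]
By \eqref{normalise} the left hand side can be made arbitrarily small, with $Q$ fixed. Hence $\delta\leq O(1/Q)$ for every $Q$, and $\delta=0$.
\end{proof}

\begin{theorem}\label{finite}
The $R$-algebra $S^\circ$ is finitely generated.
\end{theorem}

\begin{proof}
Choose $\epsilon>0$ with $(2n+5)\epsilon<1$. By Proposition \ref{peak}, Lemma \ref{ot} and the compactness of $X^{\mathrm{an}}$, there are finitely many $y_i\in S_{m_i}^\circ$, $m_i\geq1$, with $\max_i|y_i|>\ee^{-\epsilon}$ everywhere. Fix an integer $\mu>\max m_i$. For a large power $j$ of $p$, the elements $y_is^{(\mu-m_i)/j}$, with $s$ in a basis of $S^\circ_j$, form a subset of $\bS_\mu^\circ$ of loss at most $2\epsilon$.

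Let $f\in S_m^\circ$ with $m>(n+2)\mu$. By Lemma \ref{skoda} we have $f=\sum y_ig_i$ with $g_i\in\bS_{m-m_i}$ and $\|g_i\|\leq\ee^{(2n+5)\epsilon}<|\pi|^{-1}$. Apply $T$, and then an $F$-linear retraction $\KK\to F$ of norm $1$, which exists because $F$ is spherically complete. We may thus assume that $g_i\in S_{m-m_i}$. On this space the norm takes values in $|\pi|^\Z\cup\{0\}$, so $\|g_i\|\leq1$. Hence $S^\circ$ is generated in degrees at most $(n+2)\mu$.
\end{proof}

\section{Minimal models and good reduction}

\begin{proposition}\label{model}
In the situation of \S\ref{norms}, the scheme $\sX=\operatorname{Proj}S^\circ$ is a strongly $F$-regular split minimal model of $X$, and a power of $L$ extends to an ample line bundle on it. The components of $Y$ are geometrically integral. They correspond to those $v\in\mathcal V$ for which the prime
\[ \mathfrak p_v=\bigoplus_m\{s\in S_m^\circ:v(s/\sigma_v^m)>0\} \]
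is minimal among the $\mathfrak p_{v'}$, $v'\in\mathcal V$.
\end{proposition}

\begin{proof}
By Theorem \ref{finite}, $\sX$ is flat and projective with generic fibre $X$. The ring $S^\circ$ is normal, being the intersection of $S$ with valuation rings, and $\pi S^\circ=\bigcap_v\mathfrak p_v$. So $Y$ is reduced, and its components are as stated. At the generic point of the component attached to $v$, standard coordinates $f$ are \'etale coordinates on $\sX/R$, and $\Omega/\dlog f$ is a unit. Hence $\Omega$ generates $\omega_{\sX/R}$.

For $s\in F(X)^{1/p}$ we can write $T(s)=\sum_{i=0}^{p-1}\pi^{i/p}\Phi_i(s)$ with $\Phi_i(s)\in F(X)$, and similarly for sections of $L^m$. For $v\in\mathcal V$ the non-zero terms have distinct values modulo $\Z$. So if $v(s)\geq0$, then $v(\Phi_i(s))>-1$ by \eqref{cartier}, and hence $v(\Phi_i(s))\geq0$. The $\Phi_i$ therefore define $\cO_\sX$-linear maps $\cO_\sX^{1/p}\to\cO_\sX$.

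We have $\Phi_1(\pi^{1/p})=1$, and $\sX\setminus Y$ is regular. So $\sX$ is strongly $F$-regular, and in particular Cohen--Macaulay \cite[Theorems 3.1 and 3.3]{HH89}. As its canonical sheaf is trivial, it is Gorenstein. Finally, $\Phi_0(1)=1$ and $\Phi_0(\pi^{1/p}s)=\pi\Phi_{p-1}(s)$. Thus $\Phi_0$ is a Frobenius splitting of $\sX$ compatible with $Y$. It follows that $Y$ is Frobenius split, and that $(\sX,Y)$ is log canonical \cite[Theorem 3.3]{HW02}.
\end{proof}

\begin{theorem}\label{main}
Let $X/F$ be an ordinary Calabi--Yau variety. The following are equivalent.
\begin{enumerate}
\item The character $\chi$ is potentially unramified.
\item The field $\Fb(X)$ has an essential valuation.
\item $X$ has a split minimal model over a finite separable extension of $F$.
\end{enumerate}
The model in (3) can be chosen strongly $F$-regular, with geometrically integral special fibre, and such that a power of any given ample line bundle extends to an ample line bundle.
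\end{theorem}

\begin{proof}
Proposition \ref{exist} shows that (1) implies (2). Proposition \ref{model}, with $\mathcal V$ a single valuation, shows that (2) implies (3) and the last assertion.

Suppose that $X$ has a split minimal model $\sX$. We show that $\chi$ is unramified, and for this we may assume that $k=\kb$. The special fibre is reduced and connected, with trivial dualising sheaf. So $H^n(Y,\cO_Y)$ has dimension one, and Frobenius is bijective on it because $Y$ is split. Hence $H^n(\sX,\cO_\sX)$ is free of rank one and has a generator fixed by Frobenius. By Artin--Schreier theory, the map $H^n_\et(\sX,\F_p)\to H^n_\et(X_{\Fb},\F_p)$ is surjective. Both $\sX$ and $X_{\Fb}$ have no $\F_p$-cohomology in degree $n+1$, the former by proper base change. Nakayama's lemma now shows that $H^n_\et(\sX,\Z_p)\to H^n_\et(X_{\Fb},\Z_p)$ is surjective. Its image is Galois invariant.
\end{proof}

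\begin{theorem}\label{nos}
Let $k$ be finite, and let $X/F$ be an ordinary Calabi--Yau variety of dimension $n$. The following are equivalent.
\begin{enumerate}
\item The character $\chi$ is potentially unramified of weight $n$.
\item Over a finite separable extension of $F$, the variety $X$ has a split minimal model whose special fibre is normal with canonical singularities.
\end{enumerate}
\end{theorem}

\begin{proof}
In either case $\chi$ is potentially unramified, by Theorem \ref{main}. By Lemma \ref{weight}, condition (1) then says that $\dim\Sigma=0$.

Assume (1). Take $v$ as in the last assertion of Proposition \ref{exist}, and form the model attached to $\mathcal V=\{v\}$. The form $\res_v\Omega$ generates $\omega_Y$. It is regular on the normalisation of $Y$, so the conductor is trivial and $Y$ is normal. It is regular on every normal model, so $Y$ has canonical singularities.

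Assume (2), and let $v$ be the valuation given by $Y$. The Cartier operator is non-zero on $H^0(Y,\omega_Y)$. By \eqref{cartier}, the form $\Omega$ is therefore a unit multiple of a generator of $\omega_{\sX/R}$. So $v$ is essential, and $\res_v\Omega$ is regular on every normal model of $E_v$.

Suppose that $\dim\Sigma>0$. By Proposition \ref{exist} there is an essential valuation $w\neq v$. After extending $F$, choose a very ample $L$ and sections $s_1,s_2$ with $v(s_1/s_2)>0>w(s_1/s_2)$. Apply Proposition \ref{model} with $\mathcal V=\{v,w\}$, $\sigma_v=s_2$ and $\sigma_w=s_1$. Then $s_1\in\mathfrak p_v\setminus\mathfrak p_w$ and $s_2\in\mathfrak p_w\setminus\mathfrak p_v$, so the new special fibre has two components $Y_v$ and $Y_w$. The form $\res_v\Omega$ is regular on the normalisation of $Y_v$, so its extension by zero is a section of the dualising sheaf of $Y_v\cup Y_w$. Dividing by the generator $\Omega$ gives a regular function equal to $1$ on $Y_v$ and to $0$ on $Y_w$. This contradicts the connectedness of the special fibre.
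\end{proof}

\begin{corollary}\label{k3}
Let $k$ be finite, and let $X/F$ be an ordinary K3 surface whose unit root character is potentially unramified of weight $2$. Over a finite extension of $F$, the surface $X$ is the generic fibre of a smooth and proper algebraic space.
\end{corollary}

\begin{proof}
The special fibre given by Theorem \ref{nos} has only rational double points. These can be resolved simultaneously after a finite extension \cite{Art74}.
\end{proof}

We end by returning to the maximally unipotent degenerations considered in \cite[\S11]{CL16}.

\begin{corollary}\label{mum}
Let $X/F$ be a Calabi--Yau variety of dimension $n$ such that $N^n\neq0$ on $H^n_\rig(X/\cR)$. Then $X$ is ordinary, and it has a split minimal model over a finite separable extension of $F$.
\end{corollary}

\begin{proof}
We check that $H^n_\et(X_{\Fb},\Q_p)$ has a non-zero vector fixed by an open subgroup of inertia. We may assume that $k=\kb$ and that $X$ has a semistable alteration. Put $M=H^n_\rig(X/\cE^\dagger)$. Then $M\otimes\cR$ comes from a $(\varphi,N)$-module with slopes in $[0,n]$. Since $N$ lowers slopes by one, the image of $N^n$ has slope $0$. This gives a non-zero vector in $M\otimes\cR$ fixed by $\varphi$. As $M$ has a lattice stable under $\varphi$, this vector lies in $M$ \cite[Proposition 1.2.6]{Ked08}. It therefore defines a Galois invariant class in $H^n_\et(X_{\Fb},\Q_p)$, and Theorem \ref{main} applies.
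\end{proof}

\end{document}
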